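\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ddb}{i\partial\bar{\partial}}

\begin{document}

\title[Edge singularities of angle greater than $2\pi$]{K\"ahler-Einstein metrics with edge singularities of angle greater than $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider Yau's solution of the complex Monge-Amp\`ere equation for a volume form that vanishes to order $2\beta-2>0$ along a smooth hypersurface. We show that it has an edge singularity of angle $2\pi\beta$ along an open subset of the hypersurface which carries all of the induced volume. This subset is the whole hypersurface if $\beta$ is close to $1$, and it can be a proper subset for every $\beta>\frac{3}{2}$. The proof builds on S.~Brendle's use of tangential third derivatives.
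\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a smooth divisor in a compact K\"ahler manifold $(M,\omega_0)$ of dimension $n \geq 2$. We write $\Sigma=\{s=0\}$, where $s$ is a holomorphic section of a Hermitian line bundle $\Lambda$. Given $\beta>0$, $\lambda \in \mathbb{R}$, and $F \in C^\infty(M)$, consider the equation
\begin{equation}
\tag{$\star$}
\omega^n = |s|^{2\beta-2} \, e^{F-\lambda\varphi} \, \omega_0^n, \qquad \omega=\omega_0+\ddb\varphi \geq 0.
\end{equation}
If $c_1(M)+(\beta-1)\,c_1(\Lambda)=\lambda\,[\omega_0]$ and $F$ is chosen suitably, then $(\star)$ says that $\mathrm{Ric}_\omega=\lambda\,\omega$ on $M \setminus \Sigma$. For $\beta<1$, solutions are known to have an edge singularity of angle $2\pi\beta$ along $\Sigma$. This paper is about the case $\beta>1$, in which the volume form degenerates. A basic example is the Ricci flat metric whose volume form is given by a holomorphic $n$-form with simple zeros along $\Sigma$. Here $\beta=2$.

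For $\beta>1$ and $\lambda \leq 0$, Yau \cite{Yau} solved $(\star)$, with the usual normalization of $F$ if $\lambda=0$. He showed that $\omega$ is smooth on $M \setminus \Sigma$ and satisfies $\omega \leq C\,\omega_0$. Every bounded solution with $\lambda>0$ has these two properties as well (see \cite{BBEGZ}, Appendix B). The question is whether $\omega$ has an edge singularity.

We say that $p \in \Sigma$ is an \textit{edge point} if there are holomorphic coordinates $(z,\zeta) \in \mathbb{C}^{n-1} \times \mathbb{C}$ near $p$, with $\Sigma=\{\zeta=0\}$, such that the following holds near $p$:
\begin{itemize}
\item The current $\omega|_\Sigma$ is a continuous K\"ahler metric $g_\Sigma$.
\item There is a homeomorphism $\Phi(z,\zeta)=(\phi(z,\zeta),\zeta)$, equal to the identity on $\Sigma$ and a $C^1$ diffeomorphism away from $\Sigma$, such that the metric $g$ of $\omega$ satisfies
\[\Phi^*g = \big(1+O(|\zeta|^\gamma)\big) \, \big( g_\Sigma + c(z) \, |\zeta|^{2\beta-2} \, |d\zeta|^2 \big)\]
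in the sense of quadratic forms. Here $\gamma>0$, and $c$ is continuous and positive.
\end{itemize}
We denote by $Z$ the closed set of points of $\Sigma$ which are not edge points.

One cannot ask for $\Phi$ to be holomorphic when $\beta>1$. Otherwise, the directions in which $\omega$ degenerates would form a holomorphic complement of $T\Sigma$ in $TM|_\Sigma$, and already a conic in $\mathbb{CP}^2$ has no such complement.

\begin{theorem}
\label{main.theorem}
Let $\beta>1$, and let $\varphi$ be a bounded solution of $(\star)$. Then
\[\int_Z (\omega|_\Sigma)^{n-1}=0.\]
Thus, $\omega$ has an edge singularity of angle $2\pi\beta$ along an open subset of $\Sigma$ which carries the entire volume $\int_\Sigma \omega_0^{n-1}$. If $\beta<2$, this subset is dense.
\end{theorem}

The next two results concern the exceptional set.

\begin{theorem}
\label{near.one}
Fix $\lambda \leq 0$, and suppose that the data $\omega_0$ and $F$ depend continuously, in $C^\infty$, on $\beta \geq 1$ near $1$. Then there exists $\beta_*>1$ such that $Z=\emptyset$ for $1<\beta<\beta_*$. In particular, if $c_1(M)<0$ and $\Sigma$ is any smooth divisor, then for all $\beta>1$ close to $1$ there is a K\"ahler-Einstein metric with an edge singularity of angle $2\pi\beta$ along all of $\Sigma$.
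\end{theorem}

\begin{theorem}
\label{example}
For every $\beta>\frac{3}{2}$, there are a projective surface $M$, a smooth curve $\Sigma \subset M$, and a K\"ahler-Einstein solution of $(\star)$ with $\lambda=-1$ for which $Z \neq \emptyset$.
\end{theorem}

We do not determine whether $Z$ is always empty for $1<\beta \leq \frac{3}{2}$.

For $\beta<1$, Donaldson \cite{Donaldson} developed the linear theory, and Brendle \cite{Brendle} constructed Ricci flat edge metrics for $\beta<\frac{1}{2}$. The full range $\beta<1$ was treated by Jeffres, Mazzeo, and Rubinstein \cite{JMR} and, for divisors with normal crossings, by Guenancia and P\u{a}un \cite{GP}. See \cite{Rubinstein} for a survey. On Riemann surfaces, large angles cause no difficulty for the regularity theory (cf. \cite{Troyanov}). In higher dimensions, Chiang \cite{Chiang} suggested on the basis of explicit examples that Yau's degenerate solutions have conical singularities. We are not aware of an earlier result of this kind for $\beta>1$, apart from branched covers and examples with symmetry.

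Our starting point is an idea from \cite{Brendle}. There, the third derivatives of the potential and the curvature are controlled by differentiating in the directions tangent to $\Sigma$, and the remaining components are then recovered from the equation. For $\beta>1$ there is no background edge metric to compare with, since the direction in which $\omega$ degenerates is unknown. However, the tangential part of Calabi's third order quantity,
\[S=\sum_{j=1}^{n-1} \Big| \nabla \frac{\partial}{\partial z_j} \Big|_g^2,\]
does not refer to this direction. We will see that $S$ controls everything we need.

The paper is organized as follows. In Section \ref{tangential}, we show that a bound $S^{1/2} \leq C\,|\zeta|^{\gamma-\beta}$ produces an edge singularity.

In Section \ref{perturbation}, we obtain this bound whenever the potential is uniformly close to that of a flat edge. The argument is an improvement of flatness in the style of Savin \cite{Savin}. For a related treatment of linear equations on cones, see \cite{deBorbon-Edwards}.

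In Section \ref{integral}, we pass to smooth approximations of $\omega$ and prove an integral estimate for $S$. A logarithmic weight takes the place of the barrier of Jeffres \cite{Jeffres} used in \cite{Brendle}.

In Section \ref{pointwise}, we deduce a pointwise estimate at all scales along most rays normal to $\Sigma$. The idea of selecting slices which are good at all scales comes from the work of Cheeger and Naber \cite{Cheeger-Naber}.

In Section \ref{disks}, we use such rays to construct holomorphic disks transverse to $\Sigma$. These provide the coordinates required in Section \ref{perturbation}. The three theorems are proved in Sections \ref{proof.main} and \ref{proof.others}.

\section{The tangential derivatives of the metric}

\label{tangential}

Throughout, we put $a=\beta-1$ and use coordinates $(z,\zeta)$ with $\Sigma=\{\zeta=0\}$. The level sets of $\zeta$ will be called fibers, and $\omega_E$ denotes the Euclidean K\"ahler form. Given a smooth K\"ahler metric $g$ on an open subset of the chart, let $f$ be its determinant, and let
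\[V_j=\frac{\partial}{\partial z_j}, \qquad g'=(g_{j\bar{k}})_{j,k \leq n-1}, \qquad H=\det g'.\]
Let $X=\frac{\partial}{\partial \zeta}+\sum_j \sigma^j V_j$ be the lift of $\frac{\partial}{\partial \zeta}$ which is orthogonal to the fibers (cf. \cite{Schumacher}). Then
\begin{equation}
\label{splitting}
g=|dz-\sigma\,d\zeta|_{g'}^2+\frac{f}{H}\,|d\zeta|^2, \qquad |X|_g^2=\frac{f}{H}, \qquad |d\zeta|_g^2=\frac{H}{f}.
\end{equation}
If $\omega \leq K\omega_E$, it follows that $H \geq f/K$, and that $|\sigma| \leq C(K,m)$ on the set $\{H \geq m\}$.

A curve is called horizontal if $dz=\sigma\,d\zeta$ along it. If $Y$ is the horizontal lift of a vector field in the $\zeta$-plane, then $\iota_Y\omega$ vanishes on the fibers. Therefore, horizontal transport preserves the measure $\mu$ on the fibers which has density $H$ with respect to Lebesgue measure.

Let $d_z$ denote the full real derivative along the fibers. Note that a holomorphic shear $z \mapsto z+b(\zeta)$ leaves $g'$, $S$, $d_z\sigma$, and $\bar{X}\sigma$ unchanged.

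\begin{lemma}
\label{identities}
At a point where $g' \leq K$ and $H \geq m$, we have
\[|d_zg'| \leq C\,S^{\frac{1}{2}}, \qquad |Xg'|+|d_z\sigma| \leq C\,S^{\frac{1}{2}}\,|X|, \qquad |\bar{X}\sigma| \leq C\,S^{\frac{1}{2}}\,|X|^2,\]
where $C=C(n,K,m)$.
\end{lemma}

\textbf{Proof.}
We let vectors act on the coefficients of $g$. For vectors $Y,W$ of type $(1,0)$, the K\"ahler condition gives
\[(Yg)(V_j,\bar{W})=(V_jg)(Y,\bar{W})=g(\nabla_YV_j,\bar{W}).\]
This bounds $d_zg'$ and $Xg'$. Differentiating $g(X,\bar{V}_k)=0$ in any complex direction $Y$, we obtain $\sum_j g_{j\bar{k}}\,Y\sigma^j=-(Yg)(X,\bar{V}_k)$. The choices $Y=V_l$ and $Y=\bar{V}_l$ give the bound for $d_z\sigma$. For $Y=\bar{X}$, we use the identity $(\bar{X}g)(X,\bar{V}_k)=(\bar{V}_kg)(X,\bar{X})$. \\

Write $\zeta=\tau e^{i\theta}$. For a smooth map $z=\phi(\tau,\theta)$, put
\[q_\tau=\partial_\tau\phi-e^{i\theta}\,\sigma(\phi,\zeta), \qquad q_\theta=\partial_\theta\phi-i\zeta\,\sigma(\phi,\zeta).\]
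The chain rule gives
\begin{equation}
\label{commutator}
\partial_\theta q_\tau-\partial_\tau q_\theta=2i\tau\,\bar{X}\sigma+i\zeta\,d_z\sigma(q_\tau)-e^{i\theta}\,d_z\sigma(q_\theta).
\end{equation}

Now let $\omega$ be a solution of $(\star)$. Since $\Delta_{\omega_0}\varphi$ is bounded, we have $f=|\zeta|^{2a}\,e^G$ with $G \in C^{1,1/2}$.

\begin{proposition}
\label{criterion}
Suppose that $H \geq m>0$ and $S^{1/2} \leq C\,|\zeta|^{\gamma-\beta}$ at all points of $M \setminus \Sigma$ near $p$, where $0<\gamma \leq 1$. Then $p$ is an edge point.
\end{proposition}

\textbf{Proof.}
The function $\sigma$ is bounded, and Lemma \ref{identities} gives
\[|Xg'|+|d_z\sigma| \leq C\tau^{\gamma-1}, \qquad |\bar{X}\sigma| \leq C\tau^{\gamma+a-1}.\]
Since $\tau^{\gamma-1}$ is integrable, the equation $q_\tau=0$ has a unique solution $\phi(z,\zeta)$ with $\phi(z,0)=z$. It is the limit, as $\varepsilon \to 0$, of the solutions which equal $z$ at $\tau=\varepsilon$. For these we have $d_z\phi=I$ and $q_\theta=O(\varepsilon)$ at $\tau=\varepsilon$. By (\ref{commutator}), both $d_z\phi$ and $q_\theta$ satisfy linear equations in $\tau$ with integrable coefficients, so they converge too. Hence $\phi$ is of class $C^1$ for $\zeta \neq 0$, and Gronwall's inequality yields
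\[d_z\phi=I+O(\tau^\gamma), \qquad q_\theta=O(\tau^{\beta+\gamma}).\]
In particular, $\Phi=(\phi,\zeta)$ is a homeomorphism near $p$. The bound for $Xg'$ shows that $g' \circ \Phi=g_\Sigma(z)+O(\tau^\gamma)$ for some continuous positive $g_\Sigma$. Since $\varphi$ is continuous, $g_\Sigma$ represents $\omega|_\Sigma$. Finally,
\[\Phi^*(dz-\sigma\,d\zeta)=d_z\phi+q_\theta\,d\theta.\]
Substituting this into (\ref{splitting}) gives the claim, with $c=e^{G(z,0)}/\det g_\Sigma$. \\

\section{Small perturbations of the flat edge}

\label{perturbation}

In this section, we fix $\bar{\beta}>1$ and allow any $\beta \in [1,\bar{\beta}]$. Constants may depend on $n$ and $\bar{\beta}$. Let
\[u_\beta=|z|^2+\beta^{-2}\,|\zeta|^{2\beta}, \qquad P_\rho=\{|z|<\rho, \ |\zeta|^\beta<\rho\}.\]
We write $\mathrm{MA}(u)$ for the determinant of the complex Hessian, understood in the sense of \cite{Bedford-Taylor}. Then $\mathrm{MA}(u_\beta)=|\zeta|^{2a}$. To \textit{rescale} $u$ by $\rho$ means to replace it by $\rho^{-2}\,u(\rho z,\rho^{1/\beta}\zeta)$.

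\begin{lemma}
\label{one.step}
For each sufficiently small $\rho>0$, there are $\kappa,\varepsilon_0,C_\rho>0$ with the following property. Let $\varepsilon \leq \varepsilon_0$, and let $u$ be a continuous plurisubharmonic function on $P_1$ such that
\[|u-u_\beta| \leq \varepsilon, \qquad \big| \mathrm{MA}(u)-|\zeta|^{2a} \big| \leq (\kappa\varepsilon)^n.\]
Then there are a pluriharmonic function $h$ and a holomorphic map
\[\Psi(z,\zeta)=(Az+b(\zeta),c\zeta), \qquad b(0)=0, \quad c>0, \quad |\det A|\,c^\beta=1,\]
such that $\|\Psi-\mathrm{id}\|_{C^2(P_{2\rho})} \leq C_\rho\,\varepsilon$ and
\[|u \circ \Psi-h-u_\beta| \leq \tfrac{1}{2}\,\varepsilon\rho^2 \quad \text{on $P_{2\rho}$}.\]
If $u$ is even in $\zeta$, then $b$ and $h$ can be chosen even.
\end{lemma}

\textbf{Proof.}
Consider functions $u_j$ satisfying the hypotheses with $\varepsilon_j \to 0$, $\kappa_j \to 0$, and $\beta_j \to \beta$. It suffices to prove the conclusion along a subsequence.

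Let $u_j'$ solve $\mathrm{MA}(u_j')=|\zeta|^{2\beta_j-2}$ on the Euclidean ball of radius $\frac{1}{2}$, with boundary values $u_j$. Adding $\kappa_j\varepsilon_j\,(|z|^2+|\zeta|^2-1)$ to either function and using the comparison principle, we find $|u_j-u_j'| \leq \kappa_j\varepsilon_j$. So the functions $v_j=(u_j'-u_{\beta_j})/\varepsilon_j$ are bounded by $2$.

Away from $\Sigma$, we use the local coordinate $w=\zeta^{\beta_j}/\beta_j$. Then $u_j'$ is a viscosity solution of $\mathrm{MA}=1$ (see \cite{EGZ}) which is uniformly close to $|z|^2+|w|^2$. By Savin's theorem \cite{Savin}, such a solution is close to this quadratic in $C^{2,\alpha}$ on smaller sets. By the Schauder estimates, a subsequence of $v_j$ converges in $C^2_{\mathrm{loc}}$ away from $\Sigma$ to a bounded solution of
\begin{equation}
\label{linear}
\sum_{k=1}^{n-1} v_{k\bar{k}}+|\zeta|^{-2a}\,v_{\zeta\bar{\zeta}}=0.
\end{equation}
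By Proposition \ref{auxiliary}, $v$ extends continuously across $\Sigma$.

We claim that the convergence is locally uniform across $\Sigma$. Given $\eta>0$, consider a tube $\{|z-z_0| \leq d, \ |\zeta|^{\beta_j} \leq d'\}$ with $d' \leq d$. We choose $d$ so small that $v$ oscillates by less than $\eta$ on the tube. Put $L=5/d^2$. The functions
\[|z|^2 \pm L\varepsilon_j\,|z-z_0|^2+(1 \pm L\varepsilon_j)^{1-n}\,\beta_j^{-2}\,|\zeta|^{2\beta_j}+\varepsilon_j\,\big(v(z_0,0) \pm \eta \pm CLd'^2\big)\]
solve the same equation as $u_j'$. For large $j$, they lie above and below $u_j'$ on the boundary of the tube. Therefore
\[|v_j(z_0,\zeta)-v(z_0,0)| \leq \eta+CLd'^2\]
for $|\zeta|^{\beta_j} \leq d'$, locally uniformly in $z_0$. Taking $d'$ small proves the claim.

By Proposition \ref{auxiliary}, we have
\[v=h+2\,\mathrm{Re}\,\langle b(\zeta),z \rangle+\langle Bz,z \rangle-\beta^{-2}\,\mathrm{tr}(B)\,|\zeta|^{2\beta}+O(\rho^{2+\frac{1}{\beta}})\]
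on $P_{2\rho}$. Define
\[A_j=I-\tfrac{1}{2}\,\varepsilon_jB, \qquad \Psi_j=\big(A_jz-\varepsilon_j\,b(\zeta), \ |\det A_j|^{-1/\beta_j}\,\zeta\big).\]
To first order in $\varepsilon_j$, composing $u_{\beta_j}$ with $\Psi_j$ cancels the terms involving $b$ and $B$. Hence
\[|u_j \circ \Psi_j-\varepsilon_jh-u_{\beta_j}| \leq C\varepsilon_j\,\rho^{2+\frac{1}{\beta}}+o(\varepsilon_j)\]
on $P_{2\rho}$. This gives the assertion if $C\rho^{1/\bar{\beta}} \leq \frac{1}{4}$. Each step preserves evenness. \\

\begin{proposition}
\label{flatness}
There exist $\varepsilon_1>0$ and $\gamma \in (0,1]$ with the following property. Let $u$ be continuous and plurisubharmonic on $P_1$, and smooth away from $\Sigma$. Suppose that
\begin{equation}
\label{flat}
\mathrm{MA}(u)=|\zeta|^{2a}\,e^G, \qquad \sup_{P_1}|u-u_\beta| \leq \varepsilon_1, \qquad \|G\|_{C^{1,1/2}(P_1)} \leq \varepsilon_1.
\end{equation}
Then the metric $\ddb u$ satisfies $H \geq \frac{1}{2}$ and $S^{1/2} \leq C\,|\zeta|^{\gamma-\beta}$ near the origin.
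\end{proposition}

\textbf{Proof.}
We choose $\rho$ small, then $\epsilon$ small, and then $\varepsilon_1$. Put $\epsilon_k=(\frac{3}{4})^k\,\epsilon$. Given a point $x \in P_{\rho/4}$, we construct charts and rescaled potentials $u^{(k)}$ with $\mathrm{MA}(u^{(k)})=|\zeta|^{2a}\,e^{G_k}$ and
\[|u^{(k)}-u_\beta| \leq \epsilon_k, \qquad \|G_k\|_{C^{1,1/2}} \leq \tfrac{1}{2}\,(\kappa\epsilon_k)^n\]
on $P_1$, starting from $u^{(0)}=u$.

Suppose that $x$ lies in $P_{\rho/4}$ in the $k$-th chart. We apply Lemma \ref{one.step}, translate $z$ so that $z(x)=0$, and rescale by $\rho$. The translation changes $u_\beta$ by a pluriharmonic function, which we discard. The norm of $G_k$ modulo constants is multiplied by at most $C\rho^{1/\beta}$. We remove the constant by a dilation of $z$, which changes $u_\beta$ by at most $\epsilon_k/4$. This gives $u^{(k+1)}$.

First let $\beta=1$ and $\zeta(x)=0$, and suppose that $u$ is smooth. The iteration never stops. After division by $\rho^k$, the derivatives of the resulting charts converge to a constant matrix within $C\epsilon$ of the identity. The forms $\ddb u^{(k)}$ converge weakly to $\omega_E$. Therefore $|\ddb u(x)-\omega_E| \leq C\epsilon$.

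Now let $\beta$ be arbitrary and $\zeta(x) \neq 0$. The iteration stops at an index $k$ for which $\rho^k$ is comparable to $|\zeta(x)|^\beta$. In the $k$-th chart, $x$ has a definite distance from $\Sigma$ and from $\partial P_1$. We use the coordinate $w=\zeta^\beta/\beta$ near $x$, and put $v=u^{(k)}-|z|^2-|w|^2$. The previous paragraph, applied around each point with $C\epsilon_k$ in place of $\epsilon$, gives $|\ddb v| \leq C\epsilon_k$ on a ball of definite size. A solution with bounded Laplacian and positive H\"older right hand side satisfies an interior $C^{2,\alpha}$ estimate \cite{Wang}. The Schauder estimate for the differentiated equation then yields $\|v\|_{C^3} \leq C\epsilon_k$ near $x$.

All the charts preserve the fibers, and act on them by affine maps whose linear part is independent of $\zeta$. For the $k$-th chart, this linear part is $\rho^k\,(I+O(\epsilon))$. Returning to the original coordinates, we obtain $g'(x)=I+O(\epsilon)$ and $S(x)^{1/2} \leq C\epsilon_k\,\rho^{-k}$. This proves the proposition. \\

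A point $p \in \Sigma$ will be called \textit{flat} if there is a holomorphic chart centered at $p$ in which some positive multiple of $\omega$ has a potential satisfying (\ref{flat}). Propositions \ref{criterion} and \ref{flatness} have the following consequence.

\begin{corollary}
\label{flat.edge}
Every flat point is an edge point.
\end{corollary}

\section{Integral estimates for the approximating metrics}

\label{integral}

Fix $\beta>1$ and a bounded solution $\varphi$ of $(\star)$. We will use the following form of stability. Suppose that $\varphi_1,\varphi_2$ are bounded solutions of $(\omega_0+\ddb\varphi_k)^n=f_k\,e^{\varphi_k}\,\omega_0^n$, and that $|f_1-f_2| \leq \epsilon^n$. Then
\begin{equation}
\label{stability}
|\varphi_1-\varphi_2| \leq C\epsilon,
\end{equation}
where $C$ depends on the bounds for $\varphi_1,\varphi_2$. Indeed, $(1-C_1\epsilon)\,\varphi_1-C_2\epsilon$ is a subsolution of the second equation for suitable $C_1,C_2$, and the roles can be exchanged.

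The function $F'=F-(\lambda+1)\varphi$ is Lipschitz and has bounded complex Hessian. By a partition of unity and convolution, we find smooth functions $F_r$ with $|F_r-F'| \leq r$ and $|\ddb F_r|_{\omega_0} \leq C$. Let $\omega_r=\omega_0+\ddb\varphi_r$ be the smooth solution of
\[\omega_r^n=(|s|^2+r^2)^a\,e^{F_r+\varphi_r}\,\omega_0^n.\]
Since $\ddb\log(|s|^2+r^2) \geq -C\omega_0$, Yau's estimates \cite{Yau} give $|\varphi_r| \leq C$ and $\omega_r \leq C\omega_0$, uniformly in $r$. By (\ref{stability}), $|\varphi_r-\varphi|$ is bounded by a positive power of $r$. We may therefore fix an exponent $N>1$ such that, with
\[r=\delta^N, \qquad \ell=\delta^\beta,\]
we have
\begin{equation}
\label{close}
\sup_M|\varphi_r-\varphi|=o(\ell^2) \quad \text{as $\delta \to 0$}.
\end{equation}

From here to the end of Section \ref{disks}, the symbols $g,f,H,S,\sigma,\mu$ refer to $\omega_r$. We work in a fixed small chart, and fix a relatively compact neighborhood $U$ of its center. Put $t=(|\zeta|^2+r^2)^{1/2}$; we may assume $t \leq \frac{1}{2}$. Then $f$ is comparable to $t^{2a}$, and
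\begin{equation}
\label{basic}
C^{-1}\,t^{2a}\,\omega_E \leq \omega_r \leq C\,\omega_E, \qquad C^{-1}\,t^{2a} \leq H \leq K, \qquad |d\zeta|_g \leq C\,t^{-a}
\end{equation}
for fixed constants $C$ and $K$. The form $\mathrm{Ric}=-\ddb\log f$ is bounded above and below by multiples of $t^{-2}\,i\,d\zeta \wedge d\bar{\zeta}+\omega_E$. Hence
\begin{equation}
\label{ricci}
|\mathrm{Ric}(V_j,\bar{V}_k)| \leq C, \qquad |\mathrm{Ric}|_g \leq C\,t^{-2\beta}.
\end{equation}
Finally, let $D=\log(K/H) \geq 0$.

\begin{proposition}
\label{energy}
For all $L \geq 1$, we have
\[\int_U S\,\log\frac{1}{t}\ \omega_r^n \leq C, \qquad \int_{U \cap \{D<L\}} |\partial D|_g^2\,\log\frac{1}{t}\ \omega_r^n \leq CL.\]
The constant $C$ is independent of $r$ and $L$.
\end{proposition}

\textbf{Proof.}
Let $\psi=-\chi\,\log t^2$, where $\chi \geq 0$ is a cutoff function equal to $1$ on $U$. Then
\[\ddb\psi=-\chi\,r^2\,t^{-4}\,i\,d\zeta \wedge d\bar{\zeta}+O(t^{-1}),\]
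where the error is measured with respect to $\omega_E$. For any function $W \geq 0$, integration by parts and (\ref{basic}) give
\begin{equation}
\label{parts}
-C\int W\,\big(H\,r^2\,t^{-4}+t^{-1}\big)\,\omega_E^n \leq \int \psi\,\Delta W\,\omega_r^n \leq C\int W\,t^{-1}\,\omega_E^n,
\end{equation}
where all integrals are over the support of $\chi$.

The function $W=\sum_j|V_j|^2$ is bounded. By the Bochner formula and (\ref{ricci}), it satisfies $\Delta W \geq S-C$. This proves the first estimate.

Next, $H$ is the squared norm of the holomorphic section $V_1 \wedge \dots \wedge V_{n-1}$. The Bochner formula therefore gives
\[\Delta D \leq C\,\mathrm{tr}\,(g')^{-1} \leq C\,t^{-2a}.\]
Let $W=\int_0^D (1-x/L)_+\,dx$. Then $0 \leq W \leq D$ and
\[\Delta W \leq C\,t^{-2a}-L^{-1}\,|\partial D|_g^2\,1_{\{D<L\}}.\]
Since $DH \leq K$ and $D \leq C\log\frac{1}{t}$, the left hand side of (\ref{parts}) is bounded. So is $\int \psi\,t^{-2a}\,\omega_r^n$. The second estimate follows. \\

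\section{A pointwise estimate along typical rays}

\label{pointwise}

Let $\hat{g}=t^{-2\beta}g$. We denote its balls by $\hat{B}(x,R)$ and its volume measure by $d\hat{V}$. By (\ref{basic}), we have $|d\log t|_{\hat{g}} \leq C$, and the Euclidean metric is bounded by $Ct^2\hat{g}$. Thus, on $\hat{B}(x,R)$ the function $t$ is comparable to $t(x)$, and the Euclidean diameter of this ball is at most $C(R)\,t(x)$. We only use centers with $t \leq 2\delta$ in a fixed compact subset of $U$, and we take $\delta$ so small that the balls stay in $U$.

By (\ref{ricci}), small $\hat{g}$-balls are uniformly bi-Lipschitz to balls with bounded Ricci curvature. The Bishop-Gromov inequality and a covering argument give $\hat{V}(\hat{B}(x,R)) \leq C(R)$. We define
\[I_R(x)=\int_{\hat{B}(x,R)} t^{2\beta}\,S\,d\hat{V}.\]

We need the following facts about a noncollapsed limit of balls with two-sided Ricci bounds (see \cite{Anderson}, \cite{Cheeger-Colding}, \cite{CCT}, \cite{Cheeger-Naber}). The volume measures converge. The singular set is closed and has codimension at least $4$. Its complement is connected, and the metrics converge there in $C^{1,\alpha} \cap W^{2,q}$. If the singular set is not empty, then some iterated tangent cone is a singular cone $\mathbb{R}^k \times C(Y)$, where $Y$ is smooth and $k \leq 2n-4$.

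\begin{lemma}
\label{regularity}
Given $m,R,\eta>0$, there exists $\epsilon>0$ with the following property. If $H(x) \geq 2m$ and $I_{R+1}(x) \leq \epsilon$, then
\begin{equation}
\label{good}
H \geq m \quad \text{and} \quad t^\beta\,S^{\frac{1}{2}} \leq \eta
\end{equation}
on $\hat{B}(x,R)$.
\end{lemma}

\textbf{Proof.}
We have $|dH|_{\hat{g}} \leq C\,t^\beta S^{1/2}$, and we may assume $C\eta R<m$. By a continuity argument, it is enough to show the following: if $H(x_j) \geq m$ and $I_1(x_j) \to 0$, then $(t^\beta S^{1/2})(x_j) \to 0$.

Let $t_j=t(x_j)$. We replace $g$, $V_k$, and $\zeta$ by $t_j^{-2\beta}g$, $t_j^\beta V_k$, and $\zeta/t_j$. On a ball $B(x_j,4c)$ of fixed radius, the Ricci curvature, $|V_k|$, and $|\zeta|$ are bounded, and $|d\zeta|^2$ is comparable to $H$. Since $\Delta H \geq -CH$, the mean value inequality \cite{Li-Schoen} shows that the average of $H$ over $B(x_j,c)$ is at least $m/C$.

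We first check that these balls do not collapse. Let $E=\zeta(B(x_j,2c))$, and let $\psi$ be the logarithmic potential satisfying $\psi_{\zeta\bar{\zeta}}=1_E$. On $B(x_j,2c)$, we have $|\psi(\zeta)| \leq C\,|E|^{1/2}$ and $\Delta(\psi(\zeta))=|d\zeta|^2$. We integrate this identity against a cutoff function with bounded Laplacian \cite{Cheeger-Colding.cutoff}. This gives $m \leq C\,|E|^{1/2}$. The fields $V_k$ are bounded, so $B(x_j,3c)$ contains a coordinate ball of definite radius in each fiber over $E$. In the rescaled coordinates, the volume form is comparable to Lebesgue measure. Hence the volume of $B(x_j,3c)$ is bounded from below.

We pass to a limit space. Holomorphic vector fields satisfy the elliptic system $\nabla^*\nabla V=\mathrm{Ric}(V)$, so the $V_k$ subconverge in $C^1$ on the regular set. The limits are parallel because $I_1(x_j) \to 0$. They are linearly independent because of the lower bound for the average of $H$. Thus, the regular set carries $2n-2$ independent parallel real vector fields.

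Suppose that the limit has a singular point, and consider a cone $\mathbb{R}^k \times C(Y)$ as above. Its regular part is Ricci flat and also carries $2n-2$ independent parallel fields. These annihilate every component of the curvature except one, and the remaining component vanishes by Ricci flatness. So $C(Y)=\mathbb{R}^{2n-k}/\Gamma$, where $\Gamma \neq \{1\}$ acts freely on the sphere. All parallel fields are then tangent to $\mathbb{R}^k$, which contradicts $k \leq 2n-4$.

Therefore the limit of the points $x_j$ is regular, and $\nabla V_k(x_j) \to 0$. \\

Let $x$ be a point with $\zeta(x)=\delta e^{i\theta}$. Its \textit{ray} is the horizontal curve $x(\tau)$, $0 \leq \tau \leq \delta$, with $x(\delta)=x$ and $\zeta(x(\tau))=\tau e^{i\theta}$. As long as $H \geq m$, the coordinate $z$ changes by at most $C(m)\,\delta$ along the ray. We call $x$ \textit{$(m,R,\eta)$-good} if (\ref{good}) holds on $\hat{B}(x(\tau),R)$ for all $\tau \in [0,\delta]$.

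Fix a ball $B' \subset \mathbb{C}^{n-1}$ such that $\overline{B'} \times \{0\} \subset U$. Let $\mathcal{B}_\theta$ be the set of points of $B' \times \{\delta e^{i\theta}\}$ which are not $(m,R,\eta)$-good.

\begin{proposition}
\label{most.rays}
There is a constant $C$ such that
\[\limsup_{\delta \to 0}\int_0^{2\pi}\mu(\mathcal{B}_\theta)\,d\theta \leq \frac{C}{\log(1/m)}\]
for all small $m>0$ and all $R,\eta>0$.
\end{proposition}

\textbf{Proof.}
We measure sets of rays by $d\mu\,d\theta$. Since horizontal transport preserves $\mu$, this can be evaluated at any radius. Define $L$ by $Ke^{-L}=2m$. The rays with $D(x)>L/2$ have measure at most $Ce^{-L/2}$.

Suppose that $D(x) \leq L/2$ and that, as $\tau$ decreases, $D$ first reaches the value $L$ at a radius $\tau_0 \geq r$. By the Cauchy-Schwarz inequality,
\[\frac{L^2}{16} \leq \log\frac{\delta}{r}\ \int_{\tau_0}^\delta |XD|^2\,\tau\,d\tau.\]
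Moreover, $H\,|XD|^2 \leq f\,|\partial D|_g^2$. By Proposition \ref{energy}, these rays have measure at most
\[\frac{C}{L^2}\,\log\frac{\delta}{r}\ \int_{U \cap \{D<L,\ |\zeta| \leq \delta\}} |\partial D|_g^2\,\omega_r^n \leq \frac{CN}{L}.\]

On each remaining ray we have $H \geq 2m$ for $r \leq \tau \leq \delta$. Its $\hat{g}$-speed with respect to $\log\tau$ is therefore at most $C(m)$. Given $R_1$, put $R_2=R_1+C(m)$. Then
\[\sup_{r \leq \tau \leq \delta} I_{R_1}(x(\tau)) \leq \int_r^\delta I_{R_2}(x(\tau))\,\frac{d\tau}{\tau}.\]
For $\tau \geq r$, we have $d\mu\,d\theta\,d\tau/\tau \leq C\,t^{(2n-2)\beta}\,d\hat{V}$. We integrate over the remaining rays, using Fubini's theorem and the volume bound for $\hat{g}$-balls. The result is at most
\[C(R_2)\int_{U \cap \{t \leq C(R_2)\delta\}} S\,\omega_r^n,\]
which tends to $0$ by Proposition \ref{energy}. Thus, outside a set of rays of measure $o(1)$, Lemma \ref{regularity} gives (\ref{good}) on $\hat{B}(x(\tau),R_1-1)$ for all $\tau \in [r,\delta]$. As long as $H \geq m$, the portion $\tau \leq r$ of a ray has $\hat{g}$-length at most $C(m)$. So these rays are good if $R_1$ is large enough. \\

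\section{Holomorphic disks transverse to $\Sigma$}

\label{disks}

In this section, constants may depend on $m$ unless stated otherwise. Wherever (\ref{good}) holds, Lemma \ref{identities} gives
\begin{equation}
\label{small}
|d_zg'| \leq C\eta\,t^{-\beta}, \qquad |Xg'|+|d_z\sigma| \leq C\eta\,t^{-1}, \qquad |\bar{X}\sigma| \leq C\eta\,t^{a-1}.
\end{equation}
Moreover, $\hat{g}$ is comparable there to $t^{-2\beta}\,|dz-\sigma\,d\zeta|^2+t^{-2}\,|d\zeta|^2$.

The next lemma is the reason for working with $\omega_r$. Its smoothness across $\Sigma$ forces horizontal circles around $\Sigma$ to close up approximately.

\begin{lemma}
\label{section}
Let $x$ be $(m,R,\eta)$-good, where $R$ is large and $\eta$ is small. Then there is a Lipschitz map $y: \{|\zeta| \leq \delta\} \to \mathbb{C}^{n-1}$, whose graph contains the ray of $x$, such that
\begin{equation}
\label{almost.horizontal}
|dy-\sigma(y,\zeta)\,d\zeta| \leq C\eta\,t^a.
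\end{equation}
Moreover, (\ref{good}) holds on the set $\{|\zeta| \leq \delta,\ |z-y(\zeta)| \leq R\,t^\beta/C\}$.
\end{lemma}

\textbf{Proof.}
We may assume that the ray lies over $\theta=0$. Let $z=\phi(\tau,\theta)$, $0 \leq \theta \leq 2\pi$, be the horizontal lift of the circle of radius $\tau$ which starts at $x(\tau)$. This curve has bounded $\hat{g}$-length, so it stays in $\hat{B}(x(\tau),C)$. We have $q_\theta=0$, and $q_\tau=0$ for $\theta=0$. From (\ref{commutator}) and (\ref{small}), we obtain $|q_\tau| \leq C\eta\,t^a$.

Let $J(\tau)=\phi(\tau,2\pi)-\phi(\tau,0)$. Then $J(0)=0$. As long as $|J| \leq t^\beta$, the estimates (\ref{small}) hold on the segment joining the two endpoints. Hence
\[|J'| \leq C\eta\,t^{-1}\,|J|+|q_\tau(\tau,2\pi)| \leq C\eta\,t^a.\]
For small $\eta$, it follows that $|J| \leq C\eta\,\tau\,t^a$ for all $\tau \leq \delta$. The map
\[y(\tau e^{i\theta})=\phi(\tau,\theta)-\frac{\theta}{2\pi}\,J(\tau)\]
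is single-valued and has the required properties. \\

\begin{proposition}
\label{good.flat}
Given $m_0>0$, there exists $\nu \in (0,\frac{1}{6})$ with the following property. For every $m \in (0,m_0)$, there are $R,\eta,\delta_0>0$ such that $x(0)$ is a flat point of $\omega$ whenever $\delta \leq \delta_0$ and the point $x=(z_0,\zeta_0)$ satisfies these conditions:
\begin{itemize}
\item The point $x$ is $(m,R,\eta)$-good, and $H(x) \geq m_0$.
\item Each point $(z,\zeta_0)$ with $|z-z_0| \leq 2\ell$ lies within Euclidean distance $\nu\ell$ of an $(m,R,\eta)$-good point of the same fiber.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Fix $\nu$ and $m$. Consider points $x_j$ satisfying the hypotheses with $\delta_j \to 0$, $\eta_j \to 0$, and $R_j \to \infty$. It suffices to show that $x_j(0)$ is flat along a subsequence, provided that $\nu$ is small in terms of $m_0$. We pass to subsequences without further mention.

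\textit{Step 1: The coordinates.} Let $y_j$ be the map from Lemma \ref{section}. On the unit disk, the function $y_j(\delta_j\zeta)/\ell_j$ has $\bar{\partial}$-derivative $O(\eta_j)$. Subtracting a Cauchy transform, we find a holomorphic map $b_j$ with $b_j(0)=y_j(0)$ such that
\[\ell_j^{-1}\,\big(y_j(\delta_j\zeta)-b_j(\zeta)\big) \to 0 \quad \text{in $W^{1,q}$, for all $q<\infty$}.\]
Since $\sigma$ is bounded on the graph of $y_j$, we have $|b_j-b_j(0)| \leq C\delta_j$. From now on, we use the chart
\[(z,\zeta) \mapsto (b_j(\zeta)+\ell_jz,\ \delta_j\zeta),\]
and we let $\Omega_j$ be the pull-back of $\ell_j^{-2}\,\omega_{r_j}$. The estimates (\ref{small}) and (\ref{almost.horizontal}) keep their form, with $t=(|\zeta|^2+r_j^2/\delta_j^2)^{1/2}$. The bound $g' \leq C$ holds everywhere, with $C$ independent of $m$. In the new coordinates, $y_j \to 0$ in $W^{1,q}$.

\textit{Step 2: Convergence of the forms.} Every compact subset of $\mathbb{C}^{n-1} \times \{0<|\zeta| \leq 1\}$ eventually lies in the region where (\ref{small}) holds. On such a set, $g'$ converges uniformly to a constant matrix $A$ with $\det A \geq m_0$. Moreover, $|\sigma| \leq |dy_j|+o(1)$. By (\ref{splitting}), we conclude that
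\[\Omega_j \to \ddb U_\infty, \qquad U_\infty=|z|_A^2+c\,|\zeta|^{2\beta},\]
in $L^q_{\mathrm{loc}}$ away from $\Sigma$, for all $q<\infty$. Here $A$ and $c$ are bounded above and below in terms of $m_0$.

We claim that no mass concentrates on $\Sigma$. Since $g'$ is bounded, it suffices to consider the restriction of $\Omega_j$ to the disks $z=\text{const}$. Let $\chi(\zeta)$ be a cutoff function equal to $1$ near $0$, and let $\Gamma_\varsigma(\zeta)=((1-\varsigma)\,y_j(\zeta)+\varsigma z,\zeta)$. Then $\Gamma_1^*\Omega_j-\Gamma_0^*\Omega_j=d\vartheta$, where
\[\vartheta=\int_0^1 \Gamma_\varsigma^*\big(\iota_{z-y_j}\Omega_j\big)\,d\varsigma.\]
By (\ref{splitting}), we have $|\vartheta| \leq C\,|dy_j|+o(1)$ on the support of $d\chi$. By (\ref{almost.horizontal}), we have $|\Gamma_0^*\Omega_j| \leq C\,t^{2a}$. Stokes' theorem gives
\[\int \chi\,\Gamma_1^*\Omega_j \leq C\int \chi\,t^{2a}+o(1),\]
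locally uniformly in $z$. Shrinking the support of $\chi$ proves the claim.

Thus $\Omega_j \to \ddb U_\infty$ as currents. On the convex set $\{|z|<5,\ |\zeta|<\frac{3}{4}\}$, we can therefore choose potentials $U_j$ of $\Omega_j$ which converge to $U_\infty$ in $L^1_{\mathrm{loc}}$. By elliptic estimates, the convergence is locally uniform away from $\Sigma$. By Hartogs' lemma,
\begin{equation}
\label{upper}
U_j \leq U_\infty+o(1)
\end{equation}
on compact subsets, including those which meet $\Sigma$.

\textit{Step 3: Convergence along good disks.} Consider good points in the fiber of $x_j$ whose $z$-coordinates converge to some $z'$ with $|z'| \leq 3$. Let $y_j'$ be the corresponding maps from Lemma \ref{section}. On each annulus $\{\epsilon \leq |\zeta| \leq 1\}$, we have
\[|d(y_j'-y_j)| \leq C\eta_j\,\big(t^{-1}\,|y_j'-y_j|+1\big)\]
as long as $y_j'-y_j$ stays bounded. Hence $y_j' \to z'$ uniformly on the annulus. Since $\bar{\partial}y_j'=O(\eta_j)$, the Cauchy formula shows that $y_j' \to z'$ uniformly on the whole disk.

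Let $w_j(\zeta)=C_0-U_j(y_j'(\zeta),\zeta)$ for $|\zeta| \leq \frac{2}{3}$. We choose $C_0$ so that $C_0-U_j \geq 1$ on $\{|z| \leq 4,\ |\zeta| \leq \frac{2}{3}\}$. On each fiber, $C_0-U_j$ has bounded Laplacian. The Harnack and gradient estimates on the fiber give $|d_zU_j| \leq Cw_j$ along the graph of $y_j'$.

By the chain rule, the pull-back of $\partial U_j$ to this graph differs from $-\partial w_j$ by a form of size at most $C\,|d_zU_j|\,|\bar{\partial}y_j'|$. The pull-back of $\Omega_j$ is bounded. Taking the exterior derivative, we obtain an equation
\[\Delta w_j=\mathrm{div}(w_j\,\xi_j)+e_j\]
on the disk, where $\xi_j$ and $e_j$ are uniformly bounded. The functions $w_j$ are positive, and they converge locally uniformly away from $0$. By the Harnack and H\"older estimates (\cite{Gilbarg-Trudinger}, Theorems 8.17, 8.18, and 8.24), they are equicontinuous on $\{|\zeta| \leq \frac{1}{2}\}$. Consequently,
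\begin{equation}
\label{along}
(U_j-U_\infty)(y_j'(\zeta),\zeta) \to 0
\end{equation}
uniformly for $|\zeta| \leq \frac{1}{2}$.

\textit{Step 4: Conclusion.} By the second hypothesis, (\ref{along}) holds for a finite set of limits $z'$ such that each point of $\{|z| \leq 2\}$ is within $2\nu$ of one of them. On each fiber, the nonnegative function $U_\infty-U_j+o(1)$ from (\ref{upper}) has Laplacian bounded independently of $m$ and $\nu$. The Harnack inequality on balls of radius $3\nu$ gives
\[|U_j-U_\infty| \leq C_1\nu^2+o(1) \quad \text{on $\{|z| \leq 1,\ |\zeta| \leq \tfrac{1}{2}\}$},\]
where $C_1$ is independent of $m$ and $\nu$.

By (\ref{close}), the same estimate holds for a potential of $\ell_j^{-2}\,\omega$. The determinant of this metric is $|\zeta|^{2a}\,e^{G_j}$. Since $|b_j-b_j(0)| \leq C\delta_j$, the functions $G_j$ converge in $C^{1,1/2}$ to the constant $\log(\beta^2c\,\det A)$. A linear change of coordinates and a rescaling, both controlled by $m_0$, turn $U_\infty$ into $u_\beta$ on $P_1$. If $\nu$ is small in terms of $m_0$, then (\ref{flat}) holds for large $j$. \\

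\section{Proof of Theorem \ref{main.theorem}}

\label{proof.main}

Let $H_\Sigma$ be the determinant of the bounded form $\omega|_\Sigma$ in our chart. Fix a ball $B$ with closure in $B'$. The potentials $\varphi_r$ converge uniformly to the continuous function $\varphi$. By the continuity of the Monge-Amp\`ere operator \cite{Bedford-Taylor}, we have
\[\mu(B \times \{\delta e^{i\theta}\}) \to \int_B H_\Sigma\]
as $\delta \to 0$, uniformly in $\theta$. Here $\mu$ is still the fiber measure of $\omega_r$.

Given $m_0$ and $m$, we choose $\nu,R,\eta$ as in Proposition \ref{good.flat}. We may increase $R$ and decrease $\eta$. By Proposition \ref{most.rays}, for each small $\delta$ there is an angle $\theta$ with $\mu(\mathcal{B}_\theta) \leq C/\log(1/m)$. Let $\mathcal{G}$ be the set of points of $B \times \{\delta e^{i\theta}\}$ which satisfy both hypotheses of Proposition \ref{good.flat}.

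The points with $H<m_0$ have $\mu$-measure at most $m_0\,|B|$. Suppose that $x$ satisfies the first hypothesis but not the second. By (\ref{small}), we have $H \geq m_0/2$ on the ball of radius $3\ell$ about $x$ in its fiber. This ball contains a ball of radius $\nu\ell$ which lies in $\mathcal{B}_\theta$. By Fubini's theorem, the set of such points $x$ has measure at most $C(m_0)\,\mu(\mathcal{B}_\theta)$. Therefore
\[\mu(\mathcal{G}) \geq \int_B H_\Sigma-m_0\,|B|-\frac{C(m_0)}{\log(1/m)}-o(1).\]

The map $x \mapsto x(0)$ is injective on $\mathcal{G}$ and preserves $\mu$. Since $H \leq K$, its image has Lebesgue measure at least $\mu(\mathcal{G})/K$. The image lies within distance $C(m)\,\delta$ of $B$. By Proposition \ref{good.flat} and Corollary \ref{flat.edge}, it is disjoint from $Z$. Letting $\delta \to 0$, then $m \to 0$, and then $m_0 \to 0$, we obtain
\[K\,|B \setminus Z| \geq \int_B H_\Sigma.\]
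Since $B$ is arbitrary, the Lebesgue differentiation theorem shows that $H_\Sigma=0$ almost everywhere on $Z$. This proves the first assertion.

Suppose next that $Z$ contains an open subset of $\Sigma$. Let $\chi(z) \geq 0$ be a nonzero test function supported in this subset. Let $Q(\zeta)$ be the integral of $\chi\,\omega^{n-1}$ over the fiber above $\zeta$. Then $Q$ is continuous and $Q(0)=0$. The current $\ddb Q$ is the fiber integral of $\ddb\chi \wedge \omega^{n-1}$, which is bounded. Hence the mean of $Q$ over $\{|\zeta|=\tau\}$ is at most $C\tau^2$. On the other hand, the inequality $H \geq f/C$ for $\omega$ gives $Q(\zeta) \geq |\zeta|^{2a}/C$. It follows that $a \geq 1$. Thus, $Z$ is nowhere dense if $\beta<2$.

\section{Proof of Theorems \ref{near.one} and \ref{example}}

\label{proof.others}

\textbf{Proof of Theorem \ref{near.one}.}
Let $\varphi_\beta$ be the solution of $(\star)$, normalized by $\sup\varphi_\beta=0$ if $\lambda=0$. Yau's $C^0$ and Laplacian estimates are uniform as $\beta$ decreases to $1$. By uniqueness, $\varphi_\beta$ converges in $C^{1,1/2}$ to the smooth solution $\varphi_1$.

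At each $p \in \Sigma$, choose coordinates with $\Sigma=\{\zeta=0\}$ in which $\omega_0+\ddb\varphi_1$ equals $\omega_E$ at $p$. We take $\bar{\beta}=2$ and rescale by a small factor independent of $p$. The limiting metric then satisfies (\ref{flat}) for $\beta=1$, with $\varepsilon_1/2$ in place of $\varepsilon_1$. In these fixed charts, (\ref{flat}) continues to hold for all $\beta$ close to $1$. By Corollary \ref{flat.edge}, we have $Z=\emptyset$.

If $c_1(M)<0$, the class $-c_1(M)-(\beta-1)\,c_1(\Lambda)$ is K\"ahler for $\beta$ near $1$, and the K\"ahler-Einstein data can be chosen to depend smoothly on $\beta$. \\

The example for Theorem \ref{example} is a curve close to a double curve. We show that the potential sees the cone angle of the double curve at all scales at one point. For angles less than $2\pi$, the effect of colliding cone points on tangent cones was described by de Borbon and Spotti \cite{deBorbon-Spotti}. \\

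\textbf{Proof of Theorem \ref{example}.}
Let $x: Y \to \mathbb{CP}^1$ be a hyperelliptic curve of genus greater than $\beta$, with involution $\iota$. We assume that $x$ is branched over $0$, but not over $1$ or $\infty$. In $M=Y \times Y$, consider the curves
\[\Sigma_\tau=\{x_1x_2+\tau\,(x_2-1)=0\}.\]
For $\tau \neq 0$, this is the preimage of the graph of the M\"obius map $x_1=\tau\,(1-x_2)/x_2$. If $\tau$ is small, this map sends no branch value to a branch value, so $\Sigma_\tau$ is smooth. The class $K_M-a\Sigma_\tau$ is ample by our choice of the genus.

Let $\omega^\tau$ be the K\"ahler-Einstein solution of $(\star)$ for $\Sigma_\tau$, with $\lambda=-1$. We use background data which are products and are invariant under $\iota \times \mathrm{id}$. By uniqueness, $\omega^\tau$ is invariant under $\iota \times \mathrm{id}$, and $\omega^0$ is a product. The potentials have uniformly bounded Laplacian. By (\ref{stability}), they converge uniformly as $\tau \to 0$.

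Let $p$ be a point with $x_1=0$ and $x_2=1$. Near $p$, we use coordinates with $\zeta^2=x_1$ and $z=1-1/x_2$. Then $\Sigma_\tau=\{\zeta^2+\tau z=0\}$, and the potentials are even in $\zeta$. Put $\beta'=2\beta-1>2$. We will apply Lemma \ref{one.step} with $\beta'$ in place of $\beta$; note that $\mathrm{MA}(u_{\beta'})=|\zeta^2|^{2a}$.

Let $\epsilon_k=(\frac{3}{4})^k\,\epsilon$. We construct charts centered at $p$, and even rescaled potentials $u^{(k)}$ of $\omega^\tau$, such that
\[|u^{(k)}-u_{\beta'}| \leq \epsilon_k, \qquad \mathrm{MA}(u^{(k)})=|e_k(\zeta)\,\zeta^2+\tau_kz|^{2a}\,e^{G_k}\]
on $P_1$. Here $e_k$ is holomorphic, $e_k(0)=1$, $G_k(0)=0$, and
\[N_k=|\tau_k|+\sup|e_k-1|+\mathrm{Lip}(G_k) \leq c_0\,(\kappa\epsilon_k)^2.\]
Since $2a>1$, we have $|\mathrm{MA}(u^{(k)})-|\zeta|^{4a}| \leq CN_k$. So Lemma \ref{one.step} applies if $c_0$ is small.

To start, note that a potential of $\omega^0$ is a sum of two functions of one variable. One has positive continuous Laplacian, and the Laplacian of the other is $|\zeta|^{4a}$ times a positive continuous function. After subtracting harmonic functions and dilating the coordinates, we can make the rescaled potential as close to $u_{\beta'}$ as we like. We fix such a dilation and then choose $\tau \neq 0$ small. A further dilation of $z$ by a factor close to $1$ gives $u^{(0)}$.

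Given $u^{(k)}$, we apply Lemma \ref{one.step} and rescale by $\rho$. Since $b$ is even and $b(0)=0$, we have $b=\zeta^2\,\tilde{b}$ with $|\tilde{b}| \leq C_\rho\,\epsilon_k$. Put $\rho'=\rho^{1/\beta'}$. The defining function of the curve becomes
\[\rho'^2\,\zeta^2\,\big(c^2\,e_k(c\rho'\zeta)+\tau_k\,\tilde{b}(\rho'\zeta)\big)+\tau_kA\rho\,z.\]
We divide it by $\rho'^2\,(c^2+\tau_k\,\tilde{b}(0))$. Since $|A|\,c^{\beta'}=1$, this leaves a constant factor $1+O(C_\rho\,\epsilon_k|\tau_k|)$ in the density, which we remove by a dilation of $z$. We obtain
\begin{align*}
|\tau_{k+1}| &= \big(1+O(C_\rho\,\epsilon_k)\big)\,\rho^{1-2/\beta'}\,|\tau_k|, \\
\sup|e_{k+1}-1| &\leq C\rho'\,\sup|e_k-1|+C_\rho\,\epsilon_k\,|\tau_k|, \\
\mathrm{Lip}(G_{k+1}) &\leq C\rho'\,\mathrm{Lip}(G_k).
\end{align*}
The exponent $1-2/\beta'$ is positive exactly when $\beta>\frac{3}{2}$. If we choose $\rho$ small and then $\epsilon$ small, we get $N_{k+1} \leq (\frac{3}{4})^2\,N_k$. So the construction continues for all $k$.

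In the $k$-th chart, $\Sigma_\tau \cap P_1$ contains the graph $z=-e_k(\zeta)\,\zeta^2/\tau_k$ over the disk $\{|\zeta| \leq \frac{1}{2}\,|\tau_k|^{1/2}\}$. The function $u^{(k)}$ is bounded and subharmonic on this graph. Hence the part of the graph over the disk of half the radius has $\omega^\tau$-area at most $C\rho^{2k}$. In the original coordinate $\zeta$, which is a coordinate on $\Sigma_\tau$, this is a disk whose radius $d_k$ is comparable to
\[\rho^{k/\beta'}\,\rho^{k(1-2/\beta')/2}=\rho^{k/2}.\]
Its area is therefore at most $Cd_k^4$. If $p$ were an edge point, the area would be at least $d_k^2/C$. Thus $p \in Z$.

\appendix

\section{Harmonic functions on the flat edge}

\begin{proposition}
\label{auxiliary}
Let $\beta \in [1,\bar{\beta}]$. Let $v$ be a solution of (\ref{linear}) on the complement of $\Sigma$ in the Euclidean ball of radius $\frac{1}{2}$, with $|v| \leq 2$. Then $v$ extends continuously across $\Sigma$. Moreover, for each small $\rho$ there are a pluriharmonic function $h$, a Hermitian matrix $B$, and a holomorphic map $b$ on $\{|\zeta|^\beta<3\rho\}$ with $b(0)=0$, such that $|B|+\sup|b| \leq C$ and
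\[\big|v-h-2\,\mathrm{Re}\,\langle b(\zeta),z \rangle-\langle Bz,z \rangle+\beta^{-2}\,\mathrm{tr}(B)\,|\zeta|^{2\beta}\big| \leq C\rho^{2+\frac{1}{\beta}}\]
on $P_{2\rho}$. Here $C=C(n,\bar{\beta})$. If $v$ is even in $\zeta$, so are $h$ and $b$.
\end{proposition}

\textbf{Proof.}
Equation (\ref{linear}) is the Laplace equation of the metric $\ddb u_\beta$. In the coordinates $(z,|\zeta|^a\zeta)$, this metric is uniformly equivalent to the Euclidean one, and $\Sigma$ has zero capacity. So $v$ is a weak solution across $\Sigma$, and it is H\"older continuous by the De Giorgi-Nash theorem. The equation is invariant under translations in $z$. Taking difference quotients, we see that all derivatives of $v$ in the $z$-directions are continuous solutions, with uniform interior bounds.

Let $w$ be such a derivative, restricted to $z=0$. By the equation, we have $w_{\zeta\bar{\zeta}}=O(|\zeta|^{2a})$. Since $w$ is bounded, this holds across $\zeta=0$ in the sense of distributions. In particular, $w$ is Lipschitz. Let $Q$ be the quadratic term in the Taylor expansion of $v(\cdot,0)$. On $P_{2\rho}$, Taylor's formula gives
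\[v(z,\zeta)=v(0,\zeta)+2\,\mathrm{Re}\sum_k v_k(0,\zeta)\,z_k+Q(z)+O(\rho^{2+\frac{1}{\beta}}).\]
We write $Q$ as the sum of $\langle Bz,z \rangle$ and a pluriharmonic function.

We now work on the disk $\{|\zeta|^\beta<4\rho\}$. The Laplacian of the function $v(0,\zeta)+\beta^{-2}\,\mathrm{tr}(B)\,|\zeta|^{2\beta}$ is $O(|\zeta|^{2a+1})$. So this function differs by $O(\rho^{2+1/\beta})$ from the harmonic function with the same boundary values. In the same way, $v_k(0,\zeta)$ differs by $O(\rho^2)$ from a bounded harmonic function. We write the latter as $h_k+\bar{b}_k$, where $h_k$ and $b_k$ are holomorphic and $b_k(0)=0$. The functions $b_k$ are bounded on $\{|\zeta|^\beta<3\rho\}$, and the terms $\mathrm{Re}(h_k(\zeta)\,z_k)$ are pluriharmonic. Collecting terms proves the proposition.

\end{document}
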